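\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calJ}{\mathcal{J}}
\DeclareMathOperator{\md}{mid}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{Everywhere divergent convex partial sums\\ of double Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}
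\maketitle

\section{Introduction}
This article shows that Carleson's theorem does not extend to summation over the dilates of a general convex set in the plane, even if the set is smooth and strictly convex and the function is continuous.
The argument has three parts.
\begin{description}
\item[Section~\ref{sec:mart}] takes place on a torus of large dimension.
We construct a bounded function whose Fourier series has large partial sums in a certain order.
\item[Section~\ref{sec:graph}] moves this function to $\T^2$.
There the order is induced by the vertical translates of the graph of the logarithm, or of a concave piecewise linear function.
\item[Section~\ref{sec:dil}] passes from translates of a graph to dilates of a convex set and completes the proofs.
\end{description}
We first describe the problem and state the results.

\subsection{Summation over convex sets}
By a \emph{convex body} we mean a compact convex set $K\subset\R^2$ with the origin in its interior.
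For $f\in L^1(\T^2)$ let
\[
S^K_Rf(y)=\sum_{k\in\Z^2\cap RK}\hat f(k)e(k\cdot y),
\qquad
S^K_*f=\sup_{R>0}|S^K_Rf|.
\]
The problem is whether $S^K_Rf\to f$ almost everywhere as $R\to\infty$, for every convex body $K$ and every $f\in L^2(\T^2)$, or at least every continuous $f$.

In one variable such convergence is the theorem of Carleson \cite{Car66}, extended to $L^p$, $p>1$, by Hunt \cite{Hun68}.
It holds for squares by the work of Fefferman \cite{Fef71a}, Sj\"olin \cite{Sjo71}, and Tevzadze \cite{Tev70}, and Fefferman's theorem covers every polygon.
A variation norm refinement is due to Dabhi \cite{Dab25}.
The proof for polygons applies the one-dimensional theorem to each side, so its constant depends on the number of sides.
Polygons with infinitely many sides are among the open questions in Lacey's survey \cite{Lac04}, and the case of the disc is a long-standing problem.
For the related question of $L^p$ bounds for Bochner--Riesz means, no planar convex body is worse than the disc \cite{SZ01}.

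The earlier divergence results for continuous functions that we know of let the summation set vary in more than its size.
Fefferman \cite{Fef71b} used rectangles with independent side lengths.
Karagulyan \cite{Kar16} used triangular sums of varying slope and discs of varying center.
We show that the dilates of one fixed set suffice.

\begin{theorem}\label{thm:main}
There exist a centrally symmetric convex body $K\subset\R^2$, whose boundary is $C^\infty$ and has positive curvature except at two points, and a continuous function $f:\T^2\to\mathbb C$ such that
\begin{equation}\label{eq:div}
\limsup_{R\to\infty}|S^K_Rf(y)|=\infty\quad\text{for every }y\in\T^2.
\end{equation}
\end{theorem}

Thus the problem has a negative answer.
Theorem~\ref{thm:main} is an instance of a local criterion.
Its hypothesis says that suitable affine magnifications of the boundary converge to the graph of the logarithm.

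\begin{theorem}\label{thm:crit}
Let $K$ be a convex body.
Suppose that $\partial K$ contains an open $C^2$ arc with curvature $\kappa(s)>0$, where $s\in(0,s_0)$ is the arc length from one of its endpoints, and that for some sequence $\delta_j\to0$
\begin{equation}\label{eq:crit}
\frac{\kappa(\delta_ju)}{\kappa(\delta_j)}\to u^{-2}
\quad\text{locally uniformly in }u\in(0,\infty).
\end{equation}
Then \eqref{eq:div} holds for some $f\in C(\T^2)$.
\end{theorem}

Vanishing of the curvature is not essential, and divergence is the typical behavior.

\begin{corollary}\label{cor:examples}
A continuous function satisfying \eqref{eq:div} exists
\begin{enumerate}
\item for some centrally symmetric convex body whose boundary is $C^{1,\alpha}$ for all $\alpha<1$ and, away from two points, is $C^2$ with curvature at least $1$;
\item for all $K$ in a dense $G_\delta$ subset of the space of convex bodies with the Hausdorff metric.
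\end{enumerate}
\end{corollary}

Condition \eqref{eq:crit} cannot hold if the curvature is bounded both above and away from zero.
In particular, we do not decide the case of the disc.
Our results show that convexity together with only one of these two bounds does not imply convergence.

\subsection{Polygons}
The construction also shows that the constant in Fefferman's theorem cannot be made independent of the polygon.

\begin{theorem}\label{thm:poly}
For every $\nu\geq4$ there exist a centrally symmetric convex polygon $P$ with at most $\nu$ sides and a trigonometric polynomial $f$ with $\|f\|_\infty\leq1$ such that
\[
S^P_*f\geq c\sqrt{\log\nu}
\]
outside a set of measure at most $C/\log\nu$.
\end{theorem}

The slopes of the sides of these polygons form a lacunary set.
We do not know whether the rate $\sqrt{\log\nu}$ is optimal.

\subsection{Related constructions}
A sequence of random signs can be sorted by binary search.
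Each sign is placed at the midpoint of the current interval before its value is known, and the search continues to the right or to the left according to that value.
In the end a single threshold separates the positive signs from the negative ones.
This device underlies the rearrangement of the Haar system by Nikishin and Ul'yanov \cite{NU67} and Karagulyan's tree systems \cite{Kar07,Kar16}.
It is also the standard example concerning thresholds in online learning \cite{Lit88,RST15}.

We carry out the $n$-th step of such a search on the $n$-th side of a polygon.
In our arrangement of the sides this attaches a factor $e(n\theta)$ to the $n$-th sign, where $\theta$ is a variable on which the search cannot depend.
A single search then produces a Dirichlet kernel, which gains nothing in $L^2$.
The new step is to run one search for every dyadic interval $J$ in the variable $\theta$, and to nest the searches in the same way as the intervals.
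The search for $J$ produces a wave packet with positive real part on $J$, and one threshold collects the wave packets of all intervals containing $\theta$.

The remaining tools are classical.
They are the imaginary Riesz products of Salem and Zygmund \cite{SZ47}, the substitution of rapidly increasing frequencies for independent variables as in \cite{Bou83}, and the analytic logarithm used by Kahane and Katznelson \cite{KK66}.
We prove the versions that we need.

\subsection{Notation}
We identify $\T=\R/\Z$ with $[0,1)$ and put $e(t)=\exp(2\pi it)$.
The midpoint of an interval $I$ is $\md I$.
Distinct dyadic intervals have distinct midpoints.
The \emph{spectrum} of a function on a torus is the support of its Fourier transform.
The \emph{gauge} of a convex body is $\rho_K(k)=\inf\{R>0:k\in RK\}$.
The letters $c,C$ stand for positive absolute constants, and $A\lesssim B$ means $A\leq CB$.

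\section{A bounded martingale with large partial sums}\label{sec:mart}
Fix an integer $H\geq1$ and let $N=2^H-1$.
For $1\leq n\leq N$ put $h(n)=\lfloor\log_2n\rfloor$.
We use two families of dyadic subintervals of $[0,1)$:
\[
\calJ_n=\{J:|J|=2^{-h(n)-5}\},
\qquad
\calG_n=\{G:|G|=2^{-n-h(n)-4}\}.
\]
The families $\calG_n$ are pairwise disjoint.
Let $\calG$ be their union, and let $\Omega=\T^{\calG}$ with Haar probability measure $\PP$.
Write $z_G=e(x_G)$ for $x\in\Omega$.
Let $\calF_n$ be the $\sigma$-algebra generated by the $z_G$ with $G\in\calG_1\cup\dots\cup\calG_n$, with $\calF_0$ trivial.

\begin{definition}
A frequency $(m,\omega)\in\Z^{\calG}\times\Z$ is \emph{admissible} if either $m=0$, or there are $n$ and $G\in\calG_n$ such that $m_G=\pm1$ and $m_{G'}=0$ for all other $G'\in\calG_n\cup\dots\cup\calG_N$.
In the second case $G$ is unique, and we call it the \emph{leading interval}.
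The \emph{height} of an admissible frequency is
\[
\tau(m,\omega)=
\begin{cases}
\omega-n+\md G&\text{if $G\in\calG_n$ is leading and $m_G=1$},\\
+\infty&\text{otherwise}.
\end{cases}
\]
\end{definition}

For a function $F(x,\theta)$ on $\Omega\times\T$ with admissible spectrum, let $T_\lambda F$ be its Fourier projection to $\{\tau\leq\lambda\}$, and let $T_*F=\sup_{\lambda\in\R}|T_\lambda F|$.
This section is devoted to the following statement.

\begin{proposition}\label{prop:mart}
There is a trigonometric polynomial $F$ on $\Omega\times\T$ with admissible spectrum such that $\|F\|_\infty\leq1$ and
\[
\PP\bigl(T_*F(\cdot,\theta)<c_0\sqrt H\bigr)\lesssim H^{-1}
\quad\text{for every }\theta\in\T,
\]
where $c_0>0$ is an absolute constant.
\end{proposition}

\subsection{Nested binary search}
We define random intervals $G_{n,J}\in\calG_n$, for $J\in\calJ_n$, by recursion on $n$.
Start with $G_{1,J}=J$.
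Given $G_{n,J}$, put
\[
\zeta_{n,J}=z_{G_{n,J}},
\qquad
G'_{n,J}=
\begin{cases}
\text{the right half of }G_{n,J}&\text{if }\Re\zeta_{n,J}>0,\\
\text{the left half of }G_{n,J}&\text{otherwise}.
\end{cases}
\]
For $n<N$ there are two cases.
\begin{enumerate}
\item If $h(n+1)=h(n)$, let $G_{n+1,J}=G'_{n,J}$.
\item If $h(n+1)=h(n)+1$, denote the left and right halves of $J$ by $J^-$ and $J^+$.
Let $G_{n+1,J^-}$ and $G_{n+1,J^+}$ be the left and right halves of $G'_{n,J}$.
\end{enumerate}
By induction, for each $n$ the intervals $G_{n,J}$ are $\calF_{n-1}$-measurable, pairwise disjoint, and ordered in the same way as the intervals $J$.
Hence, conditionally on $\calF_{n-1}$, the variables $\zeta_{n,J}$, $J\in\calJ_n$, are independent and uniformly distributed on the unit circle.
It follows that the whole family $(\zeta_{n,J})_{n,J}$ is independent.

\begin{lemma}\label{lem:cut}
For every $(x,\theta)$ there is $\lambda=\lambda(x,\theta)\in(0,1)$ such that, for all $n$ and $J\in\calJ_n$, the inequality $\md G_{n,J}\leq\lambda$ holds exactly in the following cases:
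\begin{enumerate}
\item $\theta\notin J$ and $J$ lies to the left of $\theta$;
\item $\theta\in J$ and $\Re\zeta_{n,J}>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J_n\in\calJ_n$ contain $\theta$.
The intervals $G'_{n,J_n}$ decrease with $n$, so $\lambda=\md G'_{N,J_N}$ is an interior point of each of them.
For $J=J_n$ the claim follows from the definition of $G'_{n,J}$.
For $J\neq J_n$ it follows from the ordering of the intervals $G_{n,J}$.
\end{proof}

\subsection{The Riesz product}
Let
\[
w_n=2^{-h(n)-5}H^{-1/2},
\qquad
b_n=w_n\sum_{J\in\calJ_n}\zeta_{n,J}e(-n\md J),
\qquad
Q_n=\sum_{l\leq n}|b_l|^2.
\]
Each of the values $h=0,\dots,H-1$ is taken by $h(n)$ exactly $2^h$ times, and $\calJ_n$ has $2^{h(n)+5}$ elements.
Therefore
\begin{equation}\label{eq:sizes}
|b_n|\leq H^{-1/2},
\qquad
\E Q_N=\sum_n\sum_{J\in\calJ_n}w_n^2=\frac1{32},
\qquad
\sigma:=\sum_nw_n=\frac{\sqrt H}{32}.
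\end{equation}
Put $\chi_n=\one_{\{Q_{n-1}\leq1\}}$, and define for $0\leq n\leq N$
\[
\Pi_n(x,\theta)=\prod_{l\leq n}\bigl(1+i\chi_l\Re(b_le(l\theta))\bigr),
\qquad
Z_n(x)=\int_\T\Pi_n(x,\theta)\,d\theta.
\]
Since $\sum_l\chi_l|b_l|^2\leq2$, we have $|\Pi_n|^2\leq\exp(2)$.
Thus $|\Pi_n|\leq3$ and $|Z_n|\leq3$.
Moreover,
\begin{equation}\label{eq:diff}
\Pi_n-\Pi_{n-1}=\frac i2\chi_n\Pi_{n-1}\bigl(b_ne(n\theta)+\overline{b_n}e(-n\theta)\bigr).
\end{equation}
Here $b_n$ is a linear combination of the $z_G$, $G\in\calG_n$, with $\calF_{n-1}$-measurable coefficients.
Consequently $\Pi_n(\cdot,\theta)$ and $Z_n$ are martingales.
Also, the spectrum of \eqref{eq:diff} is admissible, with leading intervals in $\calG_n$.

A frequency of \eqref{eq:diff} has height in $(0,1)$ if and only if it comes from the term containing $b_n$ and has $\omega=n$.
Selecting $\omega=n$ in that term replaces $\Pi_{n-1}$ by $Z_{n-1}$.
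Hence, for $0<\lambda<1$,
\begin{equation}\label{eq:window}
T_\lambda\Pi_N-T_0\Pi_N
=\frac i2\sum_{n=1}^N\chi_nZ_{n-1}w_n
\sum_{\substack{J\in\calJ_n\\ \md G_{n,J}\leq\lambda}}
\zeta_{n,J}e(n(\theta-\md J)).
\end{equation}
The factors $\chi_nZ_{n-1}$ are close to $1$ with high probability.

\begin{lemma}\label{lem:good}
Outside an event of probability $O(H^{-1})$ we have $\chi_n=1$ and $|Z_n-1|\leq1/20$ for all $n$.
\end{lemma}
\begin{proof}
The $b_n$ are independent, so \eqref{eq:sizes} gives
$\operatorname{Var}Q_N\leq\sum_n\E|b_n|^4\leq H^{-1}\E Q_N$.
By Chebyshev's inequality $\PP(Q_N>1)\lesssim H^{-1}$, which takes care of $\chi_n$.

Let $\widehat\Pi_n(\omega)$ denote the Fourier coefficients in $\theta$.
Integrating \eqref{eq:diff} and using $|b_n|\leq H^{-1/2}$, we get
\[
|Z_n-Z_{n-1}|^2\leq\frac1{2H}\bigl(|\widehat\Pi_{n-1}(-n)|^2+|\widehat\Pi_{n-1}(n)|^2\bigr).
\]
We have $\widehat\Pi_{n-1}(\pm n)=\E(\widehat\Pi_N(\pm n)\mid\calF_{n-1})$.
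By orthogonality of martingale differences, Jensen's inequality, and Parseval's identity,
\[
\E|Z_N-1|^2\leq\frac1{2H}\sum_{\omega\in\Z}\E|\widehat\Pi_N(\omega)|^2\leq\frac9{2H}.
\]
Doob's maximal inequality finishes the proof.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Proposition~\ref{prop:mart}]
The function $\Pi_N$ is a trigonometric polynomial in $\theta$ with coefficients in $L^\infty(\Omega)$.
Thus $\tau$ takes finitely many values on its spectrum, and there are only finitely many distinct functions $T_\lambda\Pi_N$.

Fix $\theta$, let $J_n\in\calJ_n$ contain $\theta$, and abbreviate $\zeta_n=\zeta_{n,J_n}$.
With $\lambda=\lambda(x,\theta)$ from Lemma~\ref{lem:cut}, the right-hand side of \eqref{eq:window} equals $\frac i2(A+B)$, where
\begin{align*}
A&=\sum_n\chi_nZ_{n-1}w_n\one_{\{\Re\zeta_n>0\}}\zeta_ne(n(\theta-\md J_n)),\\
B&=\sum_n\chi_nZ_{n-1}w_n\sum_{J\in\calJ_n\text{ left of }J_n}\zeta_{n,J}e(n(\theta-\md J)).
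\end{align*}
The range of summation in $B$ does not depend on $x$.
Hence $B$ is a sum of martingale differences, and $\E|B|^2\leq9/32$ by \eqref{eq:sizes}.
It follows that $|B|\leq\sigma/100$ outside an event of probability $O(H^{-1})$.

To estimate $A$, note that $|n(\theta-\md J_n)|\leq2^{h(n)+1}2^{-h(n)-6}=1/32$.
Outside the event in Lemma~\ref{lem:good} we therefore have
\[
|\chi_nZ_{n-1}e(n(\theta-\md J_n))-1|\leq\frac1{20}+\frac\pi{16}<\frac14,
\]
and so
\[
\Re A\geq\sum_nw_n\Bigl(\max(\Re\zeta_n,0)-\frac14\Bigr).
\]
The summands on the right are independent.
Their sum has mean $(\frac1\pi-\frac14)\sigma>\sigma/15$ and variance at most $\sum_nw_n^2\leq1$.
Hence $\Re A\geq\sigma/20$ outside an event of probability $O(H^{-1})$.
Altogether, with probability $1-O(H^{-1})$,
\[
T_*\Pi_N(\cdot,\theta)\geq\frac14|A+B|\geq\frac\sigma{100}.
\]

Let $F$ be the convolution of $\Pi_N/3$ in $x$ with a product of Fej\'er kernels.
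This is a trigonometric polynomial bounded by $1$, and its spectrum is contained in that of $\Pi_N$.
As the order of the kernels increases, each of the finitely many functions $T_\lambda F(\cdot,\theta)$ tends to $T_\lambda\Pi_N(\cdot,\theta)/3$ in $L^2(\Omega)$, uniformly in $\theta$.
For a sufficiently large order the claim holds with $c_0\sqrt H=\sigma/400$.
\end{proof}

\section{Translates of a concave graph}\label{sec:graph}
For a concave function $\varphi:\R\to[-\infty,\infty)$ and a trigonometric polynomial $f$ on $\T^2$ let
\[
C_\varphi f(t,\theta)=\sup_{\lambda\in\R}
\Bigl|\sum_{\omega-\varphi(\xi)\leq\lambda}\hat f(\xi,\omega)e(\xi t+\omega\theta)\Bigr|.
\]
We need two families of such functions $\varphi$, each depending on a large parameter $L$:
\begin{align}
\varphi_L(\xi)&=L^{-1}\log\xi\ \text{ for }\xi>0,
\qquad\varphi_L(\xi)=-\infty\ \text{ for }\xi\leq0,\label{eq:log}\\
\varphi_L(\xi)&=\min\Bigl(L\xi-L,\ \min_{1\leq l\leq N}(l-1+L^{-l}\xi)\Bigr).\label{eq:pl}
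\end{align}
Every passage from one order of summation to another will use the following observation.

\begin{lemma}\label{lem:order}
Let $\Gamma$ be a finite set, and let $\tau_j:\Gamma\to(-\infty,\infty]$ converge pointwise to $\tau_\infty:\Gamma\to(-\infty,\infty]$.
If $j$ is large enough, then every set $\{\tau_\infty\leq\lambda\}$ with $\lambda\in\R$ equals $\{\tau_j\leq\lambda'\}$ for some $\lambda'\in\R$.
\end{lemma}
\begin{proof}
There are finitely many such sets.
Each can be written as $\{\tau_\infty\leq\lambda'\}$ with a number $\lambda'$ that is not a value of $\tau_\infty$, and this $\lambda'$ works for all large $j$.
\end{proof}

\subsection{Transference to two variables}
\begin{proposition}\label{prop:graph}
Let $H\geq1$, $N=2^H-1$, and let $\varphi_L$ be given by either \eqref{eq:log} or \eqref{eq:pl}.
For every sufficiently large $L$ there exist a trigonometric polynomial $f$ on $\T^2$ with $\|f\|_\infty\leq1$ and a continuous function $W:\T^2\to[0,1]$ such that
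\[
\sup_\theta\int_\T W(t,\theta)\,dt\lesssim H^{-1}
\qquad\text{and}\qquad
C_{\varphi_L}f\geq\tfrac12c_0\sqrt H\ \text{ on }\{W<1\}.
\]
\end{proposition}
\begin{proof}
Let $F$ be given by Proposition~\ref{prop:mart}.
For $G\in\calG_n$ put
\[
\xi_G=\bigl\lceil\exp(L(n-\md G))\bigr\rceil
\qquad\text{or}\qquad
\xi_G=\bigl\lceil(1-\md G)L^n+L^{\md G}\bigr\rceil
\]
in the cases \eqref{eq:log} and \eqref{eq:pl}, respectively.
Let $\vec\xi=(\xi_G)_{G\in\calG}$ and $f(t,\theta)=F(t\vec\xi,\theta)$.
All limits below are taken as $L\to\infty$, with $H$ and $F$ fixed.

Let $m\in\Z^{\calG}\setminus\{0\}$.
Up to a bounded error, $m\cdot\vec\xi$ is a nontrivial linear combination of distinct positive powers of $\exp(L)$, or of $L$.
In the second case this is because the exponents $\md G$ are distinct and are not integers.
Hence $|m\cdot\vec\xi|\to\infty$.
In particular, for large $L$ the map $(m,\omega)\mapsto(m\cdot\vec\xi,\omega)$ is injective on the spectrum of $F$.
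Moreover, for every continuous function $W_0$ on $\Omega\times\T$,
\begin{equation}\label{eq:equi}
\int_\T W_0(t\vec\xi,\theta)\,dt\to\E W_0(\cdot,\theta)
\quad\text{uniformly in }\theta,
\end{equation}
since this holds for characters and their span is uniformly dense.

We claim that every admissible frequency satisfies
\begin{equation}\label{eq:heights}
\omega-\varphi_L(m\cdot\vec\xi)\to\tau(m,\omega).
\end{equation}
If $G\in\calG_n$ is the leading interval, then $m\cdot\vec\xi=(m_G+o(1))\xi_G$, because $\xi_{G'}=o(\xi_G)$ for $G'\in\calG_1\cup\dots\cup\calG_{n-1}$.
If $m=0$ or $m_G=-1$, then eventually $m\cdot\vec\xi\leq0$.
Then $\varphi_L(m\cdot\vec\xi)\leq-L$, and \eqref{eq:heights} holds.

If $m_G=1$, we have to check that $\varphi_L(m\cdot\vec\xi)\to n-\md G$.
This is immediate for \eqref{eq:log}.
In \eqref{eq:pl} the term with $l=n$ has this limit, the terms with $l>n$ tend to $l-1\geq n$, and all other terms tend to $+\infty$.
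This proves \eqref{eq:heights}.

By Lemma~\ref{lem:order}, for large $L$ we have $C_{\varphi_L}f(t,\theta)\geq T_*F(t\vec\xi,\theta)$ everywhere.
The function $T_*F$ is continuous, so there is a continuous $W_0:\Omega\times\T\to[0,1]$ that equals $1$ where $T_*F\leq\frac12c_0\sqrt H$ and vanishes where $T_*F\geq c_0\sqrt H$.
Put $W(t,\theta)=W_0(t\vec\xi,\theta)$.
The bound for its integral follows from \eqref{eq:equi} and Proposition~\ref{prop:mart}.
\end{proof}

\subsection{Removing the exceptional set}
Let $P_+$ be the Fourier projection to $\{(\xi,\omega):\xi>0\}$.
The next lemma is the construction of \cite{KK66} with a parameter.

\begin{lemma}\label{lem:KK}
Let $\eta>0$, and let $W:\T^2\to[0,1]$ be continuous with $\int W(t,\theta)\,dt\leq\eta$ for all $\theta$.
Then there is a trigonometric polynomial $v$ with $\|v\|_\infty\leq2$ and
\[
|P_+v|\geq\frac12\log\frac1{2\eta}-1\quad\text{on }\{W=1\}.
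\]
\end{lemma}
\begin{proof}
Choose a real trigonometric polynomial $U$ with $W<U<W+\eta$.
Its mean $\mu(\theta)=\int U(t,\theta)\,dt$ lies in $(0,2\eta]$.
For fixed $\theta$, the function $\mu+2P_+U$ is a polynomial in $e(t)$ with real part $U$ on the unit circle.
Hence it has positive real part on the closed unit disc, and its value at the center is $\mu$.
The principal logarithm
\[
\Phi=\log\frac{\mu+2P_+U}{\mu}
\]
is therefore smooth on $\T^2$, has spectrum in $\{\xi>0\}$, and satisfies $|\Im\Phi|<\pi/2$.
Thus $P_+\Im\Phi=\Phi/(2i)$.
On $\{W=1\}$ we have $\Re\Phi\geq\log(U/\mu)\geq\log(1/(2\eta))$.
Take for $v$ a sufficiently long partial sum of the absolutely convergent Fourier series of $\Im\Phi$.
\end{proof}

\begin{corollary}\label{cor:everywhere}
For every $M$ there exist $L$ and a trigonometric polynomial $f$ with $\|f\|_\infty\leq1$ such that $C_{\varphi_L}f\geq M$ everywhere, where $\varphi_L$ is given by \eqref{eq:log}.
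\end{corollary}
\begin{proof}
Take $L$, $f_0$, and $W$ from Proposition~\ref{prop:graph}, and take $v$ from Lemma~\ref{lem:KK} with $\eta=C/H$.
Let $\lambda_0$ exceed all finite values of $\omega-\varphi_L(\xi)$ on the spectrum of $f_0$.
Choose an integer $D$ so large that $\omega-\varphi_L(\xi)>\lambda_0$ on the spectrum of $e(D\theta)v$, and put $3f=f_0+e(D\theta)v$.

For $\lambda\leq\lambda_0$ the partial sums of $3f$ are those of $f_0$.
For large $\lambda$ they differ from the partial sum at $\lambda_0$ by $e(D\theta)P_+v$.
Hence
\[
3C_{\varphi_L}f\geq\max\bigl(C_{\varphi_L}f_0,\tfrac12|P_+v|\bigr).
\]
If $H$ is large, then the first term is at least $3M$ on $\{W<1\}$, and the second is at least $3M$ on $\{W=1\}$.
\end{proof}

\section{Dilates of a convex body}\label{sec:dil}
We now deduce the results stated in the introduction.

\subsection{Polygons}
\begin{proof}[Proof of Theorem~\ref{thm:poly}]
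Let $H=\lfloor\log_2\nu\rfloor-1$.
Fix $L$, $f$, and $W$ as in Proposition~\ref{prop:graph} for the family \eqref{eq:pl}, and write $\varphi_L(\xi)=\min_{0\leq l\leq N}(a_l+d_l\xi)$.
For a large integer $D$ let
\[
P=\{(\xi,\omega)\in\R^2:|\omega-d_l\xi|\leq D+a_l\text{ for }0\leq l\leq N\}.
\]
This is a centrally symmetric convex polygon with at most $2(N+1)\leq\nu$ sides.
Its gauge is $\rho_P(\xi,\omega)=\max_l|\omega-d_l\xi|/(D+a_l)$, so
\[
D\bigl(\rho_P(\xi,D+\omega)-1\bigr)\to\max_l(\omega-a_l-d_l\xi)=\omega-\varphi_L(\xi)
\quad\text{as }D\to\infty.
\]
By Lemma~\ref{lem:order}, $S^P_*(e(D\theta)f)\geq C_{\varphi_L}f$ for large $D$.
The right-hand side is at least $\frac12c_0\sqrt H$ outside the set $\{W=1\}$, which has measure $O(H^{-1})$.
\end{proof}

\subsection{The curvature criterion}
Call a convex body $K$ \emph{$M$-bad} if there is a trigonometric polynomial $f$ with $\|f\|_\infty\leq1$ and spectrum in $\{|k|>M\}$ such that $S^K_*f\geq M$ everywhere.

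\begin{lemma}\label{lem:glue}
If $K$ is $M$-bad for every positive integer $M$, then \eqref{eq:div} holds for some $f\in C(\T^2)$.
\end{lemma}
\begin{proof}
Inductively choose radii $1=R_0<R_1<\dotsb$ and trigonometric polynomials $f_l$ with spectrum in $R_lK\setminus R_{l-1}K$ such that $\|f_l\|_\infty\leq1$ and $S^K_*f_l\geq l^3$ everywhere.
The function $f=\sum_{l\geq1}l^{-2}f_l$ is continuous, and
\[
S^K_Rf-S^K_{R_{l-1}}f=l^{-2}S^K_Rf_l\quad\text{for }R_{l-1}\leq R\leq R_l.
\]
Hence at every point $|S^K_Rf|\geq l/2$ for some $R\in[R_{l-1},R_l]$.
\end{proof}

Condition \eqref{eq:crit} is preserved if $\kappa$ is multiplied by a function with a positive limit at $0$.
After rescaling the sequence $\delta_j$, it is also preserved by a change of variable $s\mapsto(a+o(1))s$ with $a>0$.
We use both facts below.

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Choose orthonormal coordinates in which the given endpoint of the arc lies on the positive second axis and the arc starts out to the right of that axis.
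They need not be aligned with $\Z^2$.
The function $g(s)=\rho_K(s,1)$ is positive and convex on $\R$, and it is $C^2$ for small $s>0$.
The arc is parametrized by $s\mapsto(s,1)/g(s)$, and its curvature equals
\[
g''g^3\bigl((g-sg')^2+(g')^2\bigr)^{-3/2}.
\]
By convexity $g'$ has a finite limit at $0+$.
Hence \eqref{eq:crit} holds with $g''$ in place of $\kappa$, for a rescaled sequence that we again call $\delta_j$.

Put
\[
\epsilon_j=\delta_j^2g''(\delta_j),
\qquad
\beta_j=g'(\delta_j)+\epsilon_j/\delta_j,
\qquad
\alpha_j=g(\delta_j)-\beta_j\delta_j,
\]
and consider the convex functions
\[
g_j(u)=\epsilon_j^{-1}\bigl(g(\delta_ju)-\alpha_j-\beta_j\delta_ju\bigr),\quad u\in\R.
\]
They satisfy $g_j(1)=0$, $g_j'(1)=-1$, and $g_j''(u)\to u^{-2}$ locally uniformly on $(0,\infty)$.
Therefore
\begin{equation}\label{eq:blowup}
g_j\to-\log\ \text{ locally uniformly on }(0,\infty),
\qquad
\inf_{u\leq0}g_j(u)\to\infty.
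\end{equation}
For the second assertion fix $0<a<1$.
For large $j$ we have $g_j(a)>g_j(1)$, so $g_j\geq g_j(a)$ on $(-\infty,a]$ by convexity.
Now let $j\to\infty$ and then $a\to0$.

We also have
\[
\frac{\delta_j}{\epsilon_j}\bigl(g'(2\delta_j)-g'(\delta_j)\bigr)=g_j'(2)-g_j'(1)\to\frac12,
\]
while $g'(2\delta_j)-g'(\delta_j)\to0$.
Hence $\epsilon_j/\delta_j\to0$, the sequence $\beta_j$ is bounded, and $\alpha_j\to g(0)>0$.

Given $M$, let $L$ and $f$ be as in Corollary~\ref{cor:everywhere}, and let $\Gamma$ be the spectrum of $f$.
For large $j$ define invertible affine maps by
\[
A_j(\xi,\omega)=(\delta_j\xi,Y_j),
\qquad
Y_j=1+\frac{L\epsilon_j\omega-\beta_j\delta_j\xi}{\alpha_j}.
\]
On $\Gamma$ we have $Y_j\to1$.
By homogeneity of the gauge, for large $j$,
\[
\rho_K(A_j(\xi,\omega))=Y_jg(\delta_j\xi/Y_j)
=\alpha_j+L\epsilon_j\bigl(\omega+L^{-1}Y_jg_j(\xi/Y_j)\bigr).
\]
By \eqref{eq:blowup} the expression in the last parentheses tends to $\omega-\varphi_L(\xi)$, both for $\xi>0$ and for $\xi\leq0$.
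By Lemma~\ref{lem:order} we can fix $j$ such that every sublevel set of $\omega-\varphi_L(\xi)$ in $\Gamma$ is a sublevel set of $\rho_K\circ A_j$, and such that $\rho_K\circ A_j>0$ on $\Gamma$.

It remains to replace $A_j$ by a map that preserves the lattice.
In the standard coordinates write $A_jk=p+Bk$.
For large $D$ choose an integer vector $p_D=Dp+O(1)$ and an integer matrix $B_D=DB+O(1)$.
Then $\det B_D\neq0$.
Put
\[
f_D(y)=e(p_D\cdot y)f(B_D^{\mathsf T}y)=\sum_{k\in\Gamma}\hat f(k)e((p_D+B_Dk)\cdot y).
\]
As $D\to\infty$ we have $D^{-1}\rho_K(p_D+B_Dk)\to\rho_K(A_jk)>0$ for $k\in\Gamma$.
For large $D$ the spectrum of $f_D$ therefore lies in $\{|k|>M\}$, and another application of Lemma~\ref{lem:order} gives
\[
S^K_*f_D(y)\geq C_{\varphi_L}f(B_D^{\mathsf T}y)\geq M
\quad\text{for all }y\in\T^2.
\]
Thus $K$ is $M$-bad for every $M$, and Lemma~\ref{lem:glue} applies.
\end{proof}

\subsection{Examples}
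Let $q\geq0$ be a $\pi$-periodic, locally integrable function that is continuous and positive outside $\pi\Z$.
The function
\[
p(t)=\frac12\int_0^\pi q(t+u)\sin u\,du
\]
is positive and $\pi$-periodic, and a comparison of Fourier coefficients shows that $p+p''=q$.
Since $q\geq0$, the formula $\rho(r\cos t,r\sin t)=rp(t)$, $r\geq0$, defines a norm.
Let $K_q$ be its unit ball.
The curvature of $\partial K_q$ at the polar angle $t$ is
\[
q\,p^3\bigl(p^2+(p')^2\bigr)^{-3/2}.
\]
Hence Theorem~\ref{thm:crit} applies to $K_q$ whenever \eqref{eq:crit} holds with $q$ in place of $\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\psi\geq0$ be a smooth $1$-periodic function that vanishes on some interval but not identically.
For $t\notin\pi\Z$ put
\[
r(t)=1+\log\frac1{|\sin t|},
\qquad
\Psi(r)=\int_1^ru\,\psi(\log u)\,du,
\qquad
q(t)=\frac{\exp(-\Psi(r(t)))}{\sin^2t}.
\]
We have $\liminf_{r\to\infty}\Psi(r)/r^2>0$, and all derivatives of $\Psi$ grow at most polynomially.
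So $q$ and all its derivatives tend to $0$ at the points of $\pi\Z$, and $q$ extends by zero to a smooth function.
Thus $\partial K_q$ is $C^\infty$, and its curvature vanishes at exactly two points.

The function $\Psi$ is constant on a sequence of intervals whose lengths tend to infinity.
Choose $\delta_j\to0+$ such that $r(\delta_j)$ is the midpoint of the $j$-th of them.
For $u$ in a compact subset of $(0,\infty)$ and large $j$,
\[
\frac{q(\delta_ju)}{q(\delta_j)}=\frac{\sin^2\delta_j}{\sin^2(\delta_ju)}.
\]
This tends to $u^{-2}$ uniformly on that subset, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For the first part let $\delta_j=\exp(-2j^4)$.
The intervals $[\delta_j/j,j\delta_j]$ are pairwise disjoint.
On the $j$-th of them put $q(t)=(j\delta_j/t)^2$, so that $1\leq q(t)\leq j^4\leq\log(1/t)$.
Extend $q$ to a $\pi$-periodic function that is continuous outside $\pi\Z$ and satisfies
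\[
1\leq q(t)\leq1+\log(1/|\sin t|).
\]
Then $q$ satisfies \eqref{eq:crit}.
It lies locally in every $L^r$ with $r<\infty$, so $p\in C^{1,\alpha}$ for all $\alpha<1$.
The curvature of $\partial K_q$ is bounded away from zero, and a dilation makes it at least $1$.

For the second part, note that Hausdorff convergence of convex bodies implies pointwise convergence of their gauges.
By Lemma~\ref{lem:order} the $M$-bad bodies form an open set.
So the bodies that are $M$-bad for all $M$ form a $G_\delta$ set, and by Lemma~\ref{lem:glue} it suffices to show that this set is dense.

Let $K$ be the body constructed for Theorem~\ref{thm:main}, let $P$ be a convex polygon with the origin in its interior, and let $\epsilon>0$.
The boundary of $P+\epsilon K$ consists of translates of the sides of $P$ and translates of finitely many arcs that together make up $\partial(\epsilon K)$.
In particular, it contains an arc satisfying \eqref{eq:crit}.
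By the proof of Theorem~\ref{thm:crit}, the body $P+\epsilon K$ is $M$-bad for all $M$.
Bodies of this form are dense.
\end{proof}

\begin{remark}
Let $d\geq3$, and suppose that a convex body in $\R^d$ meets $\R^2\times\{0\}$ in one of the sets above.
Regarding $f$ as a function of $d$ variables, we obtain a continuous function on $\T^d$ whose partial sums over the dilates of that body diverge everywhere.
\end{remark}

\end{document}
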